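\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{xpl}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\ex}{\operatorname{ex}}

\title[Zariski openness of Sasaki-extremal metrics]{Zariski openness of Sasaki-extremal metrics under complex deformations}
\author{Claude}
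\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the existence of Sasaki-extremal metrics in a holomorphic or algebraic family of cones with a fixed Reeb vector field. We prove that the extremal members form a constructible subset of the base, with no assumption on automorphism groups or Futaki invariants. Those for which the torus acting on the family is maximal form a Zariski open subset. Thus the stability theorem of van Coevering, which concerns small deformations, extends to the whole base outside a proper analytic subset.

For regular Sasaki structures this shows that the constant scalar curvature K\"ahler condition is Zariski open in families of polarized manifolds with finite automorphism group, in every dimension, and constructible in arbitrary smooth families.
\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler or Sasaki metric is \emph{extremal} if the gradient of its scalar curvature is holomorphic, transversely so in the Sasaki case. The basic examples are the K\"ahler metrics of constant scalar curvature (cscK). C. LeBrun and S. R. Simanca~\cite{LS}, and then Y. Rollin, S. R. Simanca and C. Tipler~\cite{RST}, gave conditions under which an extremal K\"ahler metric survives a small change of complex structure. For Sasaki metrics, C. P. Boyer, K. Galicki and S. R. Simanca~\cite{BGS} treated small changes of the Reeb field. C. van Coevering~\cite[Theorem 1]{vC} treated small equivariant changes of the transverse complex structure, assuming that a relative Futaki invariant is nondegenerate, which is automatic for a maximal torus. Small K-polystable deformations of constant scalar curvature Sasaki metrics were treated in~\cite{TvC}. All these results are local on the parameter space.

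One expects much more: in an algebraic family of polarized manifolds with finite automorphism groups, the cscK members should form a Zariski open set. S. K. Donaldson~\cite{Don} proved this under a priori bounds on the metrics, including a Ricci bound. For K\"ahler--Einstein Fano manifolds it is a theorem of Donaldson and Y. Odaka~\cite{Don,Oda}; see also~\cite{BL}. For other polarizations the best results we know are the following two. R. Dervan~\cite{Der}, using A. Trusiani's solution of the uniform Yau--Tian--Donaldson conjecture~\cite{Tru}, showed that the cscK locus is a countable intersection of Zariski open sets. J. Zhang and K. Zhou~\cite{ZZ} proved Zariski openness for surfaces under a Sobolev bound, which holds for certain polarizations of rational surfaces. Both papers record the general statement as open.

This article proves the general statement. We do so for Sasaki-extremal metrics, regular or not, and we allow arbitrary automorphism groups.

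\subsection{Main result}

Let $T$ be a compact torus and $(Y_t)_{t\in B}$ a $T$-equivariant family of cones over Sasaki manifolds, holomorphic or algebraic (Definition~\ref{def:family}). Let $\xi$ lie in the cone $\ft^+\subset\ft$ of Reeb fields. We call $(Y_t,\xi)$ \emph{extremal} if it carries a Sasaki-extremal metric with Reeb field $\xi$. We call $T$ \emph{maximal} at $t$ if it is a maximal compact torus of the group $\Aut(Y_t,\xi)$ of automorphisms preserving $\xi$.

For a holomorphic family, a subset of $B$ is \emph{Zariski open} if its complement is a closed analytic set. It is \emph{constructible} if it is locally a finite union of differences of closed analytic sets. For an algebraic family these words have their algebraic meaning.

\begin{thm}\label{thm:main}
Let $(Y_t)_{t\in B}$ be a $T$-equivariant holomorphic or algebraic family of cones, and let $\xi\in\ft^+$.
\begin{enumerate}
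\item[(i)] The set of $t$ for which $(Y_t,\xi)$ is extremal is constructible. So is the set for which it has a Sasaki metric of constant scalar curvature.
\item[(ii)] The set of $t$ for which $(Y_t,\xi)$ is extremal and $T$ is maximal is Zariski open.
\end{enumerate}
\end{thm}

Part (ii) is the global form of \cite[Corollary 2]{vC}, and it fails without maximality (Example~\ref{ex:MU}). Part (i) gives the global form of the main theorem of~\cite{vC}. The nondegeneracy hypothesis is replaced by a condition that is also necessary, and one Reeb field serves for almost the whole family.

\begin{cor}\label{cor:global}
Let $B$ be a connected complex manifold. The following are equivalent.
\begin{enumerate}
\item[(a)] The set of $t$ such that $(Y_t,\xi)$ is extremal for some $\xi\in\ft^+$ is not contained in a countable union of proper analytic subsets.
\item[(b)] There is one quasi-regular $\xi\in\ft^+$ such that $(Y_t,\xi)$ is extremal for every $t$ outside a proper closed analytic subset.
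\end{enumerate}
In particular (b) holds if the family is equivariant for a compact connected group $G$ with $Z(G)_0=T$, and one member has a Sasaki-extremal metric with vanishing reduced scalar curvature and nondegenerate Futaki invariant relative to $G$, in the sense of~\cite{vC}.
\end{cor}

Taking $T=S^1$ answers the question for polarized manifolds.

\begin{cor}\label{cor:Kahler}
Let $(X_t,L_t)_{t\in B}$ be an algebraic family of smooth polarized varieties. The set of $t$ for which $c_1(L_t)$ contains a cscK metric is constructible, and so is the set for which it contains an extremal metric. The set of $t$ for which $c_1(L_t)$ contains a cscK metric and $\Aut(X_t,L_t)$ is finite is Zariski open.
\end{cor}

The proof uses the equivalence between existence and coercivity of the Mabuchi functional, but no form of K-stability. We perturb the Mabuchi functional by a small multiple of a divisor $\{f=0\}$ of bounded degree, and take its infimum $F(t,f)$ over all potentials. We show that $F$ is quasi-plurisubharmonic and is finite over a given coercive fibre. Over each non-coercive fibre it has a pole whose Lelong number is bounded below independently of the fibre. Siu's theorem then applies.

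Several ingredients adapt known ideas. We replace the Mabuchi functional by an approximation defined through an Aubin--Yau equation. This is a variant of the $K^\beta$ energy of T. Darvas and K. Zhang~\cite{DZ}, which rests on R. Berman's thermodynamic formalism~\cite{Ber}. We control it by differentiating the energy of a measure with respect to the class, as S. Boucksom and M. Jonsson do in~\cite{BJ}. Plurisubharmonicity of $F$ is a minimum principle in the spirit of~\cite{Kis}, and uses the positivity theorem of G. Schumacher and M. P\u{a}un~\cite{Sch,Pau}. Detecting the failure of uniform stability by a small boundary divisor is familiar for Fano varieties~\cite{ZhZh}, and is akin to Stoppa's blow-up argument~\cite{Sto}. Our smoothing procedure is modelled on Demailly's~\cite{Dem94}.

\section{Background}

\subsection{Sasaki manifolds and their cones}

Let $T$ act diagonally on $\C^N$ with weights $\lambda_1,\dots,\lambda_N$. Put $\ft^+=\{\zeta\in\ft:\lambda_i(\zeta)>0\text{ for all }i\}$, fix $\xi\in\ft^+$, and let $a_i=\lambda_i(\xi)$. A function or vector field of weight $\lambda$ has \emph{degree} $\lambda(\xi)$. For $\zeta\in\ft$ let $\gamma_\zeta(z)=(e^{\lambda_i(\zeta)/2}z_i)_i$. The maps $\gamma_{s\xi}$ are the \emph{dilations}, and \emph{invariant} will mean invariant under $T$ and dilations.

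Define $\rho$ on $\C^N\setminus0$ by $\sum|z_i|^2e^{-a_i\rho}=1$, so that $\rho\circ\gamma_{s\xi}=\rho+s$. With $dd^c=\sqrt{-1}\partial\bar\partial$, put $\eta=d^c\rho$ and $\omega=d\eta$. These are the contact form and, up to a factor $2$, the transverse K\"ahler form of the weighted Sasaki sphere $\{\rho=0\}$.

A \emph{cone} is a connected closed $T^\C$-invariant algebraic submanifold $Y\subset\C^N\setminus0$ of dimension $n+1\ge2$ on which $T$ acts effectively. Its link $M=Y\cap\{\rho=0\}$ is Sasaki with Reeb field $\xi$. We identify invariant functions and basic forms on $M$ with their dilation invariant extensions to $Y$. Stokes' formula holds for basic forms integrated against $\eta$.

\subsection{Transverse K\"ahler potentials}

Let $\chi$ be an invariant transverse K\"ahler form and $V_\chi=\int_M\chi^n\wedge\eta$. Let $\cH(\chi)$ be the set of smooth invariant $v$ with $\chi_v=\chi+dd^cv>0$. Put
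\[
\MA_\chi(v)=\frac{\chi_v^n\wedge\eta}{V_\chi},\qquad
E_\chi(v)=\frac1{(n+1)V_\chi}\sum_{j=0}^n\int_M v\,\chi_v^j\wedge\chi^{n-j}\wedge\eta .
\]
Then $E_\chi$ is a concave increasing primitive of $\MA_\chi$. For $\chi=\omega$ we write $\cH$, $V$, $\mu_u$ and $E$, and we put $dV=\mu_0$.

Below, $\mu$ denotes a smooth positive invariant probability measure. The transverse Calabi--Yau and Aubin--Yau theorems~\cite{EKA} say that the equations
\[
\MA_\chi(v)=\mu,\qquad \MA_\chi(v)=e^{\beta(v-\varphi)}dV\quad(\beta>0,\ \varphi\text{ smooth and invariant})
\]
have solutions in $\cH(\chi)$. The solution of the second is unique and depends smoothly on parameters. The solution of the first attains the supremum in
\[
E^*_\chi(\mu)=\sup_{v\in\cH(\chi)}\Big(E_\chi(v)-\int v\,d\mu\Big)\ge0 .
\]
The entropy $\Ent(\mu)=\int\log(\mu/dV)\,d\mu\geq 0$ satisfies
\begin{equation}\label{eq:Gibbs}
\int h\,d\mu\le\Ent(\mu)+\log\int e^h\,dV .
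\end{equation}

For $u,w\in\cH$ and a smooth invariant function $h$ put
\begin{gather*}
J(u)=\sup u-E(u),\qquad I(u,w)=\int(u-w)(d\mu_w-d\mu_u),\\
J_w(u)=E(w)-E(u)+\int(u-w)\,d\mu_w,\qquad
\|h\|_w^2=\frac1V\int dh\wedge d^ch\wedge(\omega+\omega_w)^{n-1}\wedge\eta .
\end{gather*}
The functional $J$ is convex and nonnegative, and $J_w(u)\ge I(u,w)/(n+1)$. If $\sup u=0$ then $J(u)\le-\int u\,d\mu_u\le(n+1)J(u)$. With $b_n=2^{1-n}$ and a constant $A$ depending only on $n$,
\begin{gather}
I(u,w)\le A\big(J(u)+J(w)\big),\qquad J(u)\le A\big(J(w)+I(u,w)\big)+C,\label{eq:triangle}\\
\|u-v\|_w^2\le A\,I(u,v)^{b_n}\big(J(u)+J(v)+J(w)\big)^{1-b_n}.\label{eq:BBEGZ}
\end{gather}
These are \cite[Theorem 1.8 and Lemma 1.9]{BBEGZ}. Their proofs use only Stokes' formula and the Cauchy--Schwarz inequality, and so apply to basic functions; see also~\cite{HL}.

\subsection{The relative Mabuchi functional}

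Put $\eta_u=\eta+d^cu$. For $\zeta\in\ft$, the function $\eta_u(\zeta)$ lies between the least and the greatest of the numbers $\lambda_i(\zeta)/a_i$. Its distribution under $\mu_u$ is independent of $u$. Let $E_\zeta$ be the primitive of $u\mapsto\eta_u(\zeta)\mu_u$ vanishing at $0$. Thus $E_\xi=E$, and $E_\zeta$ is increasing for $\zeta\in\ft^+$.

Let $\ft_0=\{\zeta:\int\eta(\zeta)dV=0\}$. For $\zeta\in\ft_0$, the functional $E_\zeta$ is unchanged by adding constants, and $|E_\zeta|\le\sup|\eta(\zeta)|\,J$. The \emph{extremal field} $\ell\in\ft_0$ is defined by requiring $\eta_u(\ell)$ to be the $L^2(\mu_u)$-projection of the transverse scalar curvature onto $\eta_u(\ft_0)$. It does not depend on $u$.

Let $-\theta$ be the transverse Ricci form of $\omega$, and let $E^\theta(u)=\partial_\tau|_{\tau=0}E_{\omega+\tau\theta}(u)$. The relative Mabuchi functional is
\[
\cK(u)=\Ent(\mu_u)+E^\theta(u)+E_\ell(u).
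\]
Define $u^\zeta$ by $\rho+u^\zeta=(\rho+u)\circ\gamma_\zeta$. Then $\cK(u^\zeta)=\cK(u)$. We call $Y$ \emph{coercive} if $\cK(u)\ge\sigma\inf_{\zeta\in\ft_0}J(u^\zeta)-C$ on $\cH$ for some $\sigma>0$ and $C$.

\begin{thm}[\cite{He,HL,ACL}]\label{thm:CC}
If $T$ is maximal, then $(Y,\xi)$ is extremal if and only if $Y$ is coercive.
\end{thm}

This is the Sasaki version of the theorems of Chen--Cheng and Berman--Darvas--Lu~\cite{CC,BDL}. For sufficiency see \cite{He} and \cite[\S5]{HL}, and for necessity \cite[\S4]{ACL}. When $\ft^+$ contains a regular Reeb field, it is also a case of \cite[Theorem B]{JP}. It will be used only in Section~\ref{sec:proof}.

It is convenient to remove the infimum over $\zeta$. Fix a finite set $\mathcal E=-\mathcal E$, nonempty and spanning $\ft_0$, and put
\[
\Pi=\max_{e\in\mathcal E}E_e\ge0,\qquad L=E_\ell+\Pi=\max_{e\in\mathcal E}E_{\ell+e},\qquad\tilde\cK=\cK+\Pi .
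\]

\begin{lem}\label{lem:penalty}
$Y$ is coercive if and only if $\tilde\cK\ge\sigma J-C$ for some $\sigma>0$ and $C$.
\end{lem}

\begin{proof}
Since $\partial_su^{s\zeta}=\eta_{u^{s\zeta}}(\zeta)$, we have $|u^\zeta-u|\le C|\zeta|$ and
\[
E_e(u^\zeta)=E_e(u)+\int\eta(e)\eta(\zeta)\,dV .
\]
The last pairing is positive definite on $\ft_0$. So each orbit contains a point where $\Pi=0$, which gives one implication. Moreover $|\zeta|\le C(\Pi(u)+\Pi(u^\zeta))\le C(\Pi(u)+J(u^\zeta))$. Hence $J(u)\le C(\Pi(u)+\inf_\zeta J(u^\zeta))$, which gives the other.
\end{proof}

\section{Deformations of Sasaki structures}

\subsection{Families of cones}

\begin{defn}\label{def:family}
Let $B$ be a reduced complex space. A \emph{$T$-equivariant holomorphic family of cones} is given, locally on $B$, by a subspace $\cY\subset(\C^N\setminus0)\times B$ that is smooth over $B$ and whose fibres $Y_t$ are cones. We require $\cY$ to be defined by finitely many polynomials in $z$, each a weight vector, with coefficients holomorphic on $B$. The family is \emph{algebraic} if $B$ is a variety and the coefficients are regular, Zariski locally.
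\end{defn}

\begin{rmk}
The embedding is only a convenience. For an abstract deformation of cones, a rational Reeb field gives a family of polarized orbifolds. Sections of enough consecutive high powers of the polarization embed one cone~\cite{RT}, and they extend to nearby fibres because $H^1$ vanishes.

A holomorphic deformation $(\mathscr F_\xi,\bar J_t)$ of $(1,1)$-type over a polydisc, as in~\cite{vC}, gives a deformation of cones. Indeed the basic Dolbeault class of $(d\eta)^{0,2}$ on $M\times B$ vanishes, because it vanishes on each fibre. After correcting $\eta$ by a basic form, $d\eta$ has type $(1,1)$, and $\eta$ defines a complex structure on $\R\times M\times B$. This remark is not used in the proofs.
\end{rmk}

We call an algebraic family \emph{normal} if $B$ is smooth, affine and irreducible, and the closure $\operatorname{Spec}\cR$ of $\cY$ in $\C^N\times B$ is flat over $B$ with normal fibres. Each weight space $\cR_\lambda$ is then a vector bundle on $B$. Its fibre at $t$ is the space of holomorphic functions of weight $\lambda$ on $Y_t$. The core of the article is the following.

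\begin{thm}\label{thm:open}
In a normal family, the set of $t$ for which $Y_t$ is coercive is Zariski open.
\end{thm}

Until Section~\ref{sec:proof} we fix a normal family. The links form a proper submersion $\pi:\cM\to B$. Near any point of $B$ we identify them by a $T$-equivariant trivialization.

A constant is \emph{uniform} if it is independent of $t\in B$. The letter $A$ denotes uniform constants, while $C$ may depend on $t$. Neither depends on the potentials under discussion. Since $B$ is not compact, this distinction is essential.

\subsection{Uniform bounds}\label{sec:uniform}

Let $\mathbb G$ be the compact bundle of complex $n$-planes in $\ker\eta$ over the sphere $\{\rho=0\}$. The lifted flow of $\xi$ is transversely holomorphic. The dual of the determinant of the tautological bundle has a metric induced by $\omega$, and its curvature $\hat\theta$ is positive along the Grassmannians. So $\hat\omega=\hat\theta+\kappa\omega$ is a transverse K\"ahler form on $\mathbb G$ for large $\kappa$.

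The fibrewise Gauss map $\Gamma:\cM\to\mathbb G$ is transversely holomorphic. We put $\theta=\Gamma^*\hat\theta$. Locally this is $dd^c$ of the logarithm of the transverse density of $dV$, so it restricts to the previous $\theta$ on each $M_t$. The fibre integral
\[
\Theta=\pi_*(\Gamma^*\hat\omega^{n+1}\wedge\eta)
\]
is a smooth closed semipositive $(1,1)$-form on $B$.

\begin{lem}\label{lem:uniform}
There are uniform constants $\alpha\in(0,1]$ and $\kappa\ge1$ such that the following hold on each fibre.
\begin{enumerate}
\item[(i)] $\int e^{-\alpha u}dV\le C$ for all invariant $\omega$-psh functions $u$ with $\sup u=0$.
\item[(ii)] $TY_t$ is spanned by holomorphic vector fields $X_1,\dots,X_q$, regular in $t$, which are weight vectors of degrees $d_j\in[-\kappa,\kappa]$.
\item[(iii)] $\theta>-\kappa\omega$, and $\theta+dd^ch<\kappa\omega$ for some smooth invariant $h$ on $M_t$.
\item[(iv)] $\ft_0$ and $\ell$ are independent of $t$.
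\end{enumerate}
\end{lem}

\begin{proof}
(i) The psh function $\rho+u$ is at most $(\min a_i)^{-1}\log^+|z|^2$. Restrict it to a general curve section through a given point of $Y_t$. Its total Riesz mass there is at most a fixed multiple of $\deg Y_t/\min a_i$, and $\deg Y_t$ is bounded. So the Lelong numbers of $u$ are uniformly bounded. Now apply the version of Skoda's integrability theorem for compact families of psh functions~\cite{Zer}.

(ii) Let $P_i$ be weight vectors defining $\cY$, and let $c=N-n-1$. The derivations
\[
h\mapsto\det\frac{\partial(h,P_{i_1},\dots,P_{i_c})}{\partial(z_{j_0},\dots,z_{j_c})}
\]
are tangent to $Y_t$ and span its tangent bundle.

(iii) The first inequality holds since $\hat\omega>0$. The $(n+1)$-fold exterior products $\sigma_k$ of the $X_j$ are anticanonical sections of bounded degrees $b_k$, with no common zero. So $(\sum|\sigma_k|^2e^{-b_k\rho})^{-1}$ is an invariant volume form, which we write as $d\rho\wedge e^hdV$. Its Ricci form is
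\[
-\theta-dd^ch=dd^c\log\sum|\sigma_k|^2e^{-b_k\rho}\ge-\max|b_k|\,\omega .
\]
Enlarge $\kappa$ accordingly.

(iv) As functions of the Reeb field, the volume and the total transverse scalar curvature are determined by the ranks of the $\cR_\lambda$~\cite{CS}. Their derivatives give $\int\eta(\zeta)dV$, $\int\eta(\zeta)\eta(\zeta')dV$, and the pairing of $\eta(\zeta)$ with the scalar curvature. These determine $\ft_0$ and $\ell$.
\end{proof}

We take the same set $\mathcal E$ for all $t$. For $\beta\ge2\kappa$ put
\[
\omega'=\omega+\theta/\beta\ge\omega/2 .
\]

\subsection{Moving potentials between fibres}

\begin{lem}\label{lem:smooth}
Let $\chi$ be $\omega$ or $\omega'$ on $M_t$. Let $v$ be invariant and $\chi$-psh, with $-H\le v\le0$ and $H\ge1$. For $0<r<r_0$ there are smooth invariant functions $v_r$, decreasing to $v$ as $r\to0$, such that
\begin{gather*}
v_r\le Cr,\qquad\int(v_r-v)\,dV\le CHr,\qquad\|v_r\|_{C^2}\le CHr^{-2},\\
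\chi+dd^cv_r\ge-\frac{\kappa(H+C)}{\log(r_0/r)}\,\chi .
\end{gather*}
The constants $r_0$ and $C$ are locally uniform in $t$.
\end{lem}

\begin{proof}
Let $\ex(y,b)$ be the time one flow of $\sum b_jX_j$ from $y$. It is holomorphic, and a submersion in $b$, for $|b_j|e^{d_j\rho(y)/2}\le r_0$. Let $\nu$ be a product of smooth radial probability measures supported in the unit discs. For a local potential $\phi$ of $\chi$ on $Y_t$ and $s\in\R^q$, put
\[
\Psi(y,s)=\int(\phi+v)\big(\ex(y,(e^{s_j}b_j)_j)\big)\,d\nu(b)-\phi(y).
\]
By the mean value property this is independent of $\phi$. The function $\phi(y)+\Psi(y,\operatorname{Re}s)$ is psh in $(y,s)$. Hence $\Psi$ is convex and increasing in $s$, and decreases to $v$ as $s\to-\infty$.

Define $v_r(y)=\Psi(y,s(y))$, where $s_j(y)=\log r-d_j\rho(y)/2$. It is invariant because the $X_j$ are weight vectors, and $v\leq v_r\le Cr$. Using $n+1$ of the $b_j$ as coordinates expresses $v_r$ through a smooth kernel of width $r$. This gives smoothness and the $C^2$ bound. For fixed $b$, the map $y\mapsto\ex(y,rb)$, projected to $M_t$ along dilations, is a diffeomorphism with Jacobian $1+O(r)$. This gives the $L^1$ bound.

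Near any point, $s(y)$ agrees to first order with the real part of a holomorphic map. The chain rule therefore gives
\[
\chi+dd^cv_r\ge\sum_j\partial_{s_j}\Psi\,dd^cs_j\ge-\frac\kappa2\Big(\sum_j\partial_{s_j}\Psi\Big)\omega .
\]
By convexity in $\log r$, the last sum is at most $(H+C)/\log(r_0/r)$.
\end{proof}

\begin{rmk}\label{rmk:disc}
The same construction applies, with $\chi=\omega$, to the total space of the family pulled back to a disc, over any smaller disc. One includes the disc coordinate among the variables in Lemma~\ref{lem:uniform}(ii). So a bounded invariant $\omega$-psh function $\Phi\le-1$ on the total space is there a decreasing limit of smooth invariant $\omega$-psh functions $(1-\epsilon_j)\Phi_{r_j}$ that belong to $\cH$ on each fibre.
\end{rmk}

\begin{lem}\label{lem:move}
Let $\chi=\omega'$ and $P=E_{\omega'}$, or let $\chi=\omega$ and let $P$ range over finitely many $E_g$ with $g\in\ft^+$. Given $K\ge1$ and $\epsilon\in(0,1)$, there is a uniform $A$ with the following property. Fix $t_0\in B$ and local coordinates there. Let $R$ be large, let $t$ and $t'$ be within $e^{-AR}$ of $t_0$, and let $v\in\cH(\chi_t)$ with $v\le0$. Then there is $v'\in\cH(\chi_{t'})$ such that
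\[
v'\le1,\qquad P_{t'}(v')\ge P_t(v)-1,
\]
and $v'\le\max(v,-KR)+\epsilon R$ outside a set of volume at most $e^{-KR}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:smooth} on $M_t$ to $\bar v=\max(v,-KR)$, with $r=e^{-A_1R}$. Put $\epsilon'=\epsilon/2K$ and $v'=(1-\epsilon')\bar v_r$. Choose the uniform constant $A_1\geq K+1$ so that $\kappa K/A_1\le\epsilon'/4$. For large $R$ we then have
\[
\chi_t+dd^cv'\ge\tfrac12\epsilon'\chi_t,\qquad v\le v'\le1,\qquad\|v'\|_{C^2}\le e^{3A_1R}.
\]
The set $\{\bar v_r-\bar v>1\}$ has volume at most $CKRr\le e^{-KR}$. Outside it, $v'\le\bar v+1+\epsilon'KR\le\bar v+\epsilon R$. Since $P_t$ is increasing, $P_t(v')\ge P_t(v)$.

Passing from $t$ to $t'$ changes both $\chi+dd^cv'$ and $P(v')$ by at most $C|t-t'|(1+\|v'\|_{C^2})^{n+2}$. So $A=3(n+3)A_1$ works.
\end{proof}

\section{Proof of main theorem}

\subsection{Energy estimates}

In this subsection we work on one fibre.

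\begin{lem}\label{lem:energy}
For each $\epsilon>0$ there are uniform constants $A_\epsilon$ and $\beta_0$ such that, for $u,w\in\cH$:
\begin{enumerate}
\item[(i)] $|E^\theta(u)|+|L(u)|\le AJ(u)+C$;
\item[(ii)] $|P(u)-P(w)|\le\epsilon J(w)+A_\epsilon I(u,w)+C$, for $P=E^\theta$ and for $P=L$;
\item[(iii)] $\big|\beta\big(E^*_{\omega'}(\mu_u)-E^*_\omega(\mu_u)\big)-E^\theta(u)\big|\le\epsilon J(u)+C$ for $\beta\ge\beta_0$, where $C$ may depend on $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $h$ as in Lemma~\ref{lem:uniform}(iii), and replace $\omega$ by $\omega-dd^ch/2\kappa$ and $\theta$ by $\theta+dd^ch/2$. This translates the potentials and changes every term in the statement by a bounded amount. So we may assume $-\kappa\omega\le\theta\le\kappa\omega$.

Suppose $\sup u=0$. Then all the integrals $V^{-1}\int u\,\omega_u^i\wedge\theta^k\wedge\omega^{n-i-k}\wedge\eta$ are bounded by $AJ(u)$. This gives (i). For $\tau=1/\beta$ small and $|s-1|\le\kappa\tau$, it also gives the Taylor expansion
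\begin{equation}\label{eq:Taylor}
\Big|E_{\omega'}(su)-E(u)-(s-1)\int u\,d\mu_u-\tau E^\theta(u)\Big|\le A\tau^2J(u).
\end{equation}

For (ii) it is enough to treat $P=E^\theta$ and $P=E_e$ with $e\in\ft_0$. The differential of $P$ at $v$ is a signed measure $\nu_v$ of total mass zero. In the first case,
\[
\nu_v=V^{-1}(n\theta\wedge\omega_v^{n-1}-\bar\theta\omega_v^n)\wedge\eta,\qquad|\bar\theta|\le n\kappa .
\]
In the second case $\nu_v=\eta_v(e)\mu_v$, and for smooth invariant $\phi$
\[
\frac d{ds}\int\phi\,d\nu_{sv}=-\frac nV\int\eta_{sv}(e)\,d\phi\wedge d^cv\wedge\omega_{sv}^{n-1}\wedge\eta .
\]
In both cases integration by parts and Cauchy--Schwarz give
\[
\Big|\int\phi\,d(\nu_v-\nu_0)\Big|\le A\|\phi\|_v\|v\|_v\le A\|\phi\|_vJ(v)^{1/2}.
\]
By the Poincar\'e inequality, $|\int\phi\,d\nu_0|\le C\|\phi\|_0\le\|\phi\|_0^2+C$. Take $\phi=u-w$ and let $v$ run along the segment from $w$ to $u$. Then (ii) follows from \eqref{eq:BBEGZ}, Young's inequality and \eqref{eq:triangle}.

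For (iii), first take $s=1-\kappa\tau$. Then $su\in\cH(\omega')$, so \eqref{eq:Taylor} gives
\[
E^*_{\omega'}(\mu_u)\ge E^*_\omega(\mu_u)+\tau E^\theta(u)-A\tau^2J(u).
\]
Next take $s=1+\kappa\tau$. Up to a constant, each element of $\cH(\omega')$ is $sw$ with $w\in\cH$ and $\sup w=0$. By \eqref{eq:Taylor}, $E_{\omega'}(sw)-s\int w\,d\mu_u$ is at most
\[
E^*_\omega(\mu_u)-J_u(w)+\kappa\tau\int w\,(d\mu_w-d\mu_u)+\tau E^\theta(w)+A\tau^2J(w).
\]
Integration by parts and \eqref{eq:BBEGZ} bound the integral by $AI(u,w)^{1/2}(J(u)+J(w))^{1/2}$. Using (ii) and \eqref{eq:triangle}, for small $\tau$ the whole expression is at most
\[
E^*_\omega(\mu_u)+\tau\big(E^\theta(u)+\epsilon J(u)+C\big)+\Big(\tau A_\epsilon-\frac1{n+1}\Big)I(u,w).
\]
The last term is nonpositive once $\tau$ is below a uniform bound.
\end{proof}

The next estimate is a Moser--Trudinger inequality. We prove it in order to see that the constant is uniform.

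\begin{lem}\label{lem:MT}
For $p>0$ there is a uniform $A_p$ such that $\log\int e^{-pu}dV\le A_pJ(u)+C$ for all $u\in\cH$ with $\sup u=0$.
\end{lem}

\begin{proof}
Let $\mu_w$ be proportional to $e^{-pu}dV$, with $\sup w=0$. The left side equals $-p\int u\,d\mu_w-\Ent(\mu_w)$. By \eqref{eq:Gibbs} and Lemma~\ref{lem:uniform}(i), $\Ent(\mu_w)\ge\alpha J(w)-C$. By integration by parts and \eqref{eq:BBEGZ},
\[
-\int u\,d\mu_w\le C+A\|u\|_w\|w\|_w\le C+\epsilon J(w)+A_\epsilon J(u).
\]
Take $\epsilon=\alpha/p$.
\end{proof}

\subsection{A perturbed functional}

Let $f\ne0$ be a holomorphic function on $Y_t$ of weight $\lambda$ and degree $d>0$. Then $\psi_f=d^{-1}\log|f|^2-\rho$ is invariant and $\omega$-psh. Put
\[
\Lambda_f(u)=E^*_\omega(\mu_u)+\int\psi_f\,d\mu_u=E(u)+\int(\psi_f-u)\,d\mu_u .
\]
The next lemma says that a suitable $f$ of bounded degree makes $\Lambda_f(u)$ almost as negative as $-J(u)$.

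\begin{lem}\label{lem:section}
There is a uniform $A$ such that, for each $k\ge1$ and $u\in\cH$, there is a holomorphic weight vector $f$ of degree $d\in(k,k+A)$ with $\sup_M|f|=1$ and
\[
\Lambda_f(u)\le-J(u)+\frac1k\big(\Ent(\mu_u)+AJ(u)\big)+C .
\]
Here $C$ may depend on $k$.
\end{lem}

\begin{proof}
Normalize $u$ so that $\sup u=u(y_0)=0$ with $y_0\in M$. On a coordinate ball of fixed size about $y_0$, the Ohsawa--Takegoshi theorem~\cite{OT} gives a holomorphic $f_0$ with $f_0(y_0)=1$ and $\int|f_0|^2e^{-k(\rho+u)}\le C$.

Cut $f_0$ off and solve $\bar\partial$ on $Y$, with the volume form $d\rho\wedge e^hdV$ of Lemma~\ref{lem:uniform}(iii) and the weight
\[
k(\rho+u)+\kappa\rho+\log(1+|z|^2)+(n+1)\log|z-y_0|^2 .
\]
The total curvature is at least the K\"ahler form $dd^c\log(1+|z|^2)$. Also $Y$, being a Stein space minus a point, has a complete K\"ahler metric. So the $L^2$ estimate of~\cite{Dem82} applies. It gives a holomorphic $\tilde f$ with $\tilde f(y_0)=1$ and
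\[
\int_Y|\tilde f|^2e^{-k(\rho+u)-\kappa\rho}(1+|z|^2)^{-n-2}\,d\rho\wedge dV\le C .
\]

The measure here is $T$-invariant, so each weight component of $\tilde f$ obeys the same bound. Convergence at $\rho=\pm\infty$ forces the degree of a nonzero component to lie between $k+\kappa$ and $k+\kappa+(n+2)\max a_i$. By normality its weight is in the semigroup generated by the $\lambda_i$, so only finitely many weights can occur. Hence some component has modulus at least $1/C$ at $y_0$. Rescaling it gives $f$ with $\sup_M|f|=1$ and $\int_M|f|^2e^{-ku}dV\le C$.

Finally, on $M$ we have $\psi_f-u=\frac1d(\log|f|^2-ku)-\frac{d-k}du$. Integrate against $\mu_u$ and use \eqref{eq:Gibbs}.
\end{proof}

For $\varphi$ invariant and $\omega$-psh, define
\[
\cG(\varphi)=\inf_\mu\Big(\Ent(\mu)+\beta E^*_{\omega'}(\mu)+\beta\int\varphi\,d\mu\Big).
\]
This is increasing in $\varphi$, continuous along decreasing sequences, and $\beta$-Lipschitz for the sup norm. By \eqref{eq:Gibbs},
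\begin{equation}\label{eq:dual}
\cG(\varphi)\ge\beta E_{\omega'}(v)-\log\int e^{\beta(v-\varphi)}dV\qquad\text{for all }v\in\cH(\omega').
\end{equation}
If $\varphi$ is smooth, equality holds for the solution $v$ of
\begin{equation}\label{eq:AY}
\MA_{\omega'}(v)=e^{\beta(v-\varphi)}dV,
\end{equation}
as one sees by taking $\mu=\MA_{\omega'}(v)$. In that case $\cG(\varphi)=\beta E_{\omega'}(v)$.

Let $0<\delta\le\alpha/4$. Take $\beta$ so large that $g_e=(\beta-\delta)\xi-\ell-e$ lies in $\ft^+$ for all $e\in\mathcal E$. For $u\in\cH$ put $\varphi=(1-\delta/\beta)u+(\delta/\beta)\psi_f$, and define
\[
\cD_{t,f}(u)=\cG(\varphi)-(\beta-\delta)E(u)+L(u)=\cG(\varphi)-\min_{e\in\mathcal E}E_{g_e}(u).
\]
This is unchanged by adding constants to $u$, and is Lipschitz in $u$ for the sup norm. Set
\[
F(t,f)=\inf_{u\in\cH}\cD_{t,f}(u).
\]
Replacing $\psi_f$ by the smooth function $\psi_f^\varepsilon=d^{-1}\log(|f|^2+\varepsilon e^{d\rho})-\rho$ defines $\cD^\varepsilon$ and $F^\varepsilon$. They decrease to $\cD$ and $F$ as $\varepsilon\to0$. We put $F(t,0)=-\infty$.

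\begin{prop}\label{prop:compare}
For each $\epsilon>0$ there is a uniform $\beta_0$ such that, for $\beta\ge\beta_0$,
\begin{align}
\cD_{t,f}(u)&\le\tilde\cK(u)+\delta\Lambda_f(u)+\epsilon J(u)+C,\label{eq:upper}\\
F(t,f)&\ge\inf_{\cH}\big(\tilde\cK+\delta\Lambda_f-\epsilon J\big)-C,\label{eq:lower}
\end{align}
with $C$ independent of $f$.
\end{prop}

\begin{proof}
Every $\mu$ is $\mu_w$ for some $w\in\cH$, and $\int u\,d\mu_w-E(u)=J_w(u)-E^*_\omega(\mu_w)$. So $\cD_{t,f}(u)$ is the infimum over $w$ of
\[
\Ent(\mu_w)+\beta(E^*_{\omega'}-E^*_\omega)(\mu_w)+\delta\Lambda_f(w)+(\beta-\delta)J_w(u)+L(u).
\]
Taking $w=u$ and using Lemma~\ref{lem:energy}(iii) gives \eqref{eq:upper}. For any $w$, parts (ii) and (iii) of that lemma bound the expression below by
\[
\tilde\cK(w)+\delta\Lambda_f(w)-\epsilon J(w)+\Big(\frac{\beta-\delta}{n+1}-A_\epsilon\Big)I(u,w)-C .
\]
For large $\beta$ this gives \eqref{eq:lower}.
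\end{proof}

\subsection{Variation formulae}

In the next lemma the family has been pulled back to a disc with coordinate $t$, and $dd^c$ is taken on the total space. The functions $u,v,\varphi$ are smooth and invariant. Part (ii) is the argument of~\cite{Sch,Pau}.

\begin{lem}\label{lem:variation}
\begin{enumerate}
\item[(i)] If $u_t\in\cH$ and $v_t\in\cH(\omega')$ for each $t$, then
\begin{align*}
(n+1)V\,dd^cE_\zeta(u_t)&=\pi_*\big[(\eta_u(\zeta)\omega_u^{n+1}-\eta(\zeta)\omega^{n+1})\wedge\eta\big],\\
(n+1)V_{\omega'}\,dd^cE_{\omega'}(v_t)&=\pi_*\big[((\omega'_v)^{n+1}-(\omega')^{n+1})\wedge\eta\big].
\end{align*}
\item[(ii)] If $\omega+dd^c\varphi\ge0$ and $v_t$ solves \eqref{eq:AY} for each $t$, then $\omega'+dd^cv\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $m=\eta_{su}(\zeta)$, so that $dm=-\iota_\zeta\omega_{su}$. For a basic $1$-form $a$, contracting $a\wedge\omega_{su}^{n+1}=0$ with $\zeta$ gives
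\[
a(\zeta)\,\omega_{su}^{n+1}=(n+1)\,dm\wedge a\wedge\omega_{su}^n .
\]
Let $\phi$ be a test function on the disc. Integrate by parts twice, using this identity first with $a=d^cu$ and then with $a=d^c\phi$. This gives
\begin{align*}
\frac d{ds}\int\phi\,m\,\omega_{su}^{n+1}\wedge\eta
&=-(n+1)\int m\,d\phi\wedge d^cu\wedge\omega_{su}^n\wedge\eta\\
&=(n+1)\int u\,m\,dd^c\phi\wedge\omega_{su}^n\wedge\eta .
\end{align*}
Integrating over $s\in[0,1]$ gives the first formula. The second is the same computation with $m=1$.

(ii) In transverse coordinates $(x,t)$ let $\phi$ be a potential of $\omega'+dd^cv$. The equation reads $\log\det(\phi_{i\bar j})=\beta\phi-\beta p$, where $p$ is a potential of $\omega+dd^c\varphi$. We must show that the invariant function $c=\phi_{t\bar t}-\phi^{i\bar j}\phi_{t\bar j}\phi_{i\bar t}$ is nonnegative.

At a given point choose coordinates with $\phi_{i\bar j}=\delta_{ij}$ and $\phi_{t\bar j}=0$. Applying $\partial_t\partial_{\bar t}$ to the equation gives
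\[
\sum_kc_{k\bar k}=\beta c-\beta p_{t\bar t}-\sum_{j,k}|\phi_{t\bar j\bar k}|^2\le\beta c .
\]
So $c\ge0$ at its minimum on each fibre.
\end{proof}

\subsection{Plurisubharmonicity}

Fix a weight $\lambda$ of degree $d>0$, and suppose that $\cR_\lambda$ is a free module of rank $l$. Then $F$ is a function on the affine variety $W=B\times\C^l$.

\begin{prop}\label{prop:psh}
There is a constant $C_0$ such that $F+C_0h$ is psh, or identically $-\infty$, for each local potential $h$ of $\Theta$.
\end{prop}

\begin{proof}
It suffices to treat $F^\varepsilon$, with $C_0$ independent of $\varepsilon$. For fixed $u$, the condition $u\in\cH$ is open in $t$, and $\cD^\varepsilon_{t,f}(u)$ is continuous in $(t,f)$. So $F^\varepsilon$ is upper semicontinuous. We check the submean inequality on a small closed holomorphic disc in $W$. Pull the family back to the disc, denote its coordinate by $t$, and drop $f$ from the notation.

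\emph{Boundary values.} Let $b>F^\varepsilon$ be continuous on the circle $|t|=1$. Cover the circle by finitely many open arcs, on each of which one fixed potential has $\cD^\varepsilon_t<b$. Interpolate between these potentials by convex combinations on very short arcs, where $\cD^\varepsilon_t$ remains bounded. We obtain a smooth family $u_t\in\cH$ for which the mean of $\cD_t^\varepsilon(u_t)$ exceeds that of $b$ by as little as we wish. Extend it to a smooth family $u_t\in\cH$ on the closed disc.

\emph{An envelope.} Put $u^\pm=u\pm C(1-|t|^2)$. For large $C$, the function $u^-$ is $\omega$-psh, while $\omega+dd^cu^+$ has a negative eigenvalue at every point. Subtracting a constant from $u$, we may assume $u^+\le-1$. Let $\Phi$ be the largest invariant $\omega$-psh function below $u^+$ over the open disc. Then $u^-\le\Phi\le u^+$. We claim that
\begin{equation}\label{eq:HCMA}
(\omega+dd^c\Phi)^{n+1}=0
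\end{equation}
in the sense of Bedford--Taylor, in foliation charts.

As $\Phi$ is bounded, this measure does not charge proper analytic sets. So we may work where those coordinates $z_i$ that are not identically zero do not vanish. There $T^\C$ acts as a subtorus of the coordinate torus, and the total space of the family of cones is a product $T^\C\times Z$. Choose linear coordinates $(x_0,x')$ on $T^\C/T\cong\ft$ with $\xi=\partial/\partial x_0$. Then $\rho+\Phi=x_0+U(x',y)$ with $y\in Z$.

Writing $x'_i=\log|w_i|^2$, we regard $U$ as a psh function on $(\C^*)^{\dim T-1}\times Z$, invariant under the compact torus. Equation \eqref{eq:HCMA} becomes $(dd^cU)^{n+1}=0$. Small domains $\{|x'-x'_0|^2+|y-y_0|^2<r^2\}$ are strictly pseudoconvex and torus invariant. By \cite[Proposition 9.1]{BT}, there is a unique psh function that equals $U$ outside such a domain and has zero Monge--Amp\`ere measure inside, and it is at least $U$. By uniqueness it is torus invariant, so it defines an invariant $\omega$-psh function $\tilde\Phi\ge\Phi$.

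Because of the negative eigenvalue, $\tilde\Phi-u^+$ has no local maximum. Hence $\tilde\Phi\le u^+$, and so $\tilde\Phi=\Phi$. This proves \eqref{eq:HCMA}.

\emph{Conclusion.} Fix $s<1$. By Remark~\ref{rmk:disc} there are smooth $\omega$-psh functions $\Phi_j\downarrow\Phi$ over a neighbourhood of $|t|\le s$. Let $e_0$ be a potential of $\pi_*(\omega^{n+1}\wedge\eta)/((n+1)V)$, and put $e_j(t)=E(\Phi_{j,t})+e_0(t)$. By Lemma~\ref{lem:variation}(i),
\[
(n+1)V\,dd^ce_j=\pi_*(\omega_{\Phi_j}^{n+1}\wedge\eta).
\]
So the $e_j$ are subharmonic and decrease to a bounded function. By \eqref{eq:HCMA} and continuity of the Monge--Amp\`ere operator along decreasing sequences, the limit is harmonic.

The function $\varphi_j=(1-\delta/\beta)\Phi_j+(\delta/\beta)\psi^\varepsilon_f$ is $\omega$-psh on the total space. The forms $\omega$ and $\omega'$ are semipositive and bounded by a fixed multiple of $\Gamma^*\hat\omega$, and $\eta_{\Phi_j}(g_e)$ is bounded. So Lemma~\ref{lem:variation} gives
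\[
dd^c\cG(\varphi_{j,t})\ge-\tfrac12C_0\Theta,\qquad-dd^cE_{g_e}(\Phi_{j,t})\ge-\tfrac12C_0\Theta-C_1dd^ce_j,
\]
where $C_0$ and $C_1$ do not depend on the disc, on $j$ or on $\varepsilon$. Taking the maximum over $e$, we see that $\cD^\varepsilon_t(\Phi_{j,t})+C_0h+C_1e_j$ is subharmonic.

Apply the submean inequality on $|t|=s$ and let $j\to\infty$. The contribution of $e_j$ tends to zero. By Dini's lemma, $\limsup_j\sup|\Phi_j-u|\le C(1-s)$ over this circle. As $F^\varepsilon(0)\le\cD^\varepsilon_0(\Phi_{j,0})$, we obtain
\[
F^\varepsilon(0)+C_0h(0)\le\frac1{2\pi}\int_{|t|=s}\big(\cD_t^\varepsilon(u_t)+C_0h\big)\,d\arg t+C(1-s).
\]
Let $s\to1$, and then let $b$ decrease to $F^\varepsilon$.
\end{proof}

If $F\not\equiv-\infty$, it therefore has Lelong numbers $\nu(F,x)$. We normalize them so that $\log|x-x_0|$ has Lelong number $1$ at $x_0$.

\begin{prop}\label{prop:algebraic}
If $F\not\equiv-\infty$ and $c>0$, then $\{x\in W:\nu(F,x)\ge c\}$ is a closed algebraic subset of $W$.
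\end{prop}

\begin{proof}
Embed $B$ as a closed subvariety of an affine space. Taking $u=0$ and $\mu=\MA_{\omega'}(0)$ in the definitions gives
\[
F(t,f)\le\log\sup_{M_t}\frac{\MA_{\omega'}(0)}{dV}+\delta\sup_{M_t}\psi_f .
\]
On the sphere, $\omega$ and $\hat\theta$ have semialgebraic coefficients, and $\Gamma$ is semialgebraic. A continuous semialgebraic function on a closed set has polynomial growth. Hence $F\le C\log(2+|t|+|f|)$ on $W$.

Let $\bar B$ be a smooth projective compactification of $B$ with divisorial boundary, and let $\omega_{\bar B}$ be a K\"ahler form on it. The mass $\int_B\Theta\wedge\omega_{\bar B}^{\dim B-1}$ is the integral of a smooth form on the compact manifold $\mathbb G\times\bar B$ over the semialgebraic submanifold $(\Gamma,\pi)(\cM)$. It is therefore finite. By the Skoda--El Mir theorem \cite[Chapter III]{DemB}, $\Theta$ extends to a closed positive current on $\bar B$. Its local potentials $h$ are locally bounded above, and are smooth on $B$.

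Let $s_D$ be a local equation of the boundary of $W$ in $\bar B\times\mathbb P^l$. For large $C$, the function $F+C_0h+C\log|s_D|$ is psh off the boundary and locally bounded above. So it extends as a psh function, and on $W$ it has the same Lelong numbers as $F$. By Siu's theorem \cite[Chapter III]{DemB}, the upper level sets of its Lelong numbers are analytic. Thus the closure of our set in $\bar B\times\mathbb P^l$ is analytic, and by Chow's theorem it is algebraic.
\end{proof}

\subsection{Lelong numbers}

\begin{prop}\label{prop:Lelong}
Suppose $F\not\equiv-\infty$. For each $c\in(0,1)$ there is a uniform $c'>0$, depending on $c,\beta,\delta,\lambda$, with the following property. Suppose that on some fibre $Y_{t_0}$ there are $u_j\in\cH$ and functions $f_j$ of weight $\lambda$ with
\[
\sup_M|f_j|=1,\qquad J(u_j)\to\infty,\qquad\cD_{t_0,f_j}(u_j)\le-2cJ(u_j).
\]
Then $\nu(F,(t_0,f))\ge c'$ for some $f\ne0$.
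\end{prop}

\begin{proof}
Fix a large $j$. Write $u=u_j$, $\psi=\psi_{f_j}$ and $R=J(u)$, and normalize $\sup u=0$. We first find a uniform $A$ such that
\begin{equation}\label{eq:ball}
F(t,f)\le-cR\qquad\text{whenever }|(t,f)-(t_0,f_j)|\le e^{-AR}.
\end{equation}

Let $\varphi=(1-\delta/\beta)u+(\delta/\beta)\psi$. Since $4\delta\le\alpha$, Cauchy--Schwarz and Lemmas~\ref{lem:uniform}(i) and~\ref{lem:MT} give $\int e^{-2\beta\varphi}dV\le e^{A_0R}$ with $A_0$ uniform. So for every measurable set $\Sigma$,
\begin{equation}\label{eq:small}
\int_\Sigma e^{-\beta\varphi}dV\le e^{A_0R/2}\operatorname{vol}(\Sigma)^{1/2}.
\end{equation}
Put $K=(A_0+1)/\alpha$ and $\epsilon=c/4\beta$. Take $A>dK$ large enough for Lemma~\ref{lem:move}.

Let $(t,f)$ be as in \eqref{eq:ball}. Use Lemma~\ref{lem:move}, with the functionals $E_{g_e}$, to move $u$ to a potential $u'$ on $M_t$. Put
\[
\varepsilon=e^{-dKR},\qquad\psi'=\psi_f^\varepsilon,\qquad\varphi'=(1-\delta/\beta)u'+(\delta/\beta)\psi'.
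\]
Then $\varphi'\le C$, and $\psi'\le\psi+C$ wherever $\psi\ge-KR$. Let $v\in\cH(\omega'_t)$, with $\sup v=0$, give equality in \eqref{eq:dual} for $\varphi'$. Use Lemma~\ref{lem:move} again to move $v$ back to a potential $v'$ on $M_{t_0}$.

Let $\Sigma$ be the union of $\{u<-KR\}$, $\{\psi<-KR\}$ and the two exceptional sets from Lemma~\ref{lem:move}. By Lemma~\ref{lem:uniform}(i), its volume is at most $Ce^{-\alpha KR}$. We split $\int e^{\beta(v'-\varphi)}dV_{t_0}$ into three parts.
\begin{itemize}
\item On $\Sigma$ we use $v'\le1$ and \eqref{eq:small}. The contribution is at most $1$.
\item On $\{v<-KR\}\setminus\Sigma$ we have $v'\le(\epsilon-K)R$. By \eqref{eq:small}, the contribution is again at most $1$.
\item Elsewhere $v'\le v+\epsilon R$ and $\varphi'\le\varphi+\epsilon R+C$.
\end{itemize}
Since $\int v\,dV_t\ge-C$ for $t$ near $t_0$, Jensen's inequality gives $\int e^{\beta(v-\varphi')}dV_t\ge1/C$. Therefore
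\[
\int e^{\beta(v'-\varphi)}dV_{t_0}\le Ce^{2\beta\epsilon R}\int e^{\beta(v-\varphi')}dV_t .
\]
Now \eqref{eq:dual} and the energy inequality in Lemma~\ref{lem:move} give $\cG_t(\varphi')\le\cG_{t_0}(\varphi)+cR/2+C$. Also $E_{g_e,t}(u')\ge E_{g_e,t_0}(u)-1$ for each $e$. Hence
\[
F(t,f)\le\cD^\varepsilon_{t,f}(u')\le-2cR+cR/2+C .
\]
As $C$ is independent of $j$, this proves \eqref{eq:ball} for large $j$.

Pass to a subsequence with $f_j\to f\ne0$. The psh function $F+C_0h$ is bounded above near $(t_0,f)$. Its supremum over the ball of radius $r$ about $(t_0,f_j)$ is convex in $\log r$. By \eqref{eq:ball}, for each fixed small $r$ the upper limit of this supremum as $j\to\infty$ is at most $C+(c/A)\log r$. So the Lelong number at $(t_0,f)$ is at least $c'=c/A$.
\end{proof}

\subsection{Main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Let $Y_{t_1}$ be coercive. We find a Zariski neighbourhood of $t_1$ over which every fibre is coercive.

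\emph{Choice of weights.} Suppose $Y_{t_0}$ is not coercive. By Lemma~\ref{lem:penalty} there are $u_j$ with $\tilde\cK(u_j)\le J(u_j)/j-j$. Lemma~\ref{lem:energy}(i) shows that $J(u_j)\to\infty$, and that $\Ent(\mu_{u_j})\le AJ(u_j)$ for large $j$. So for a uniform $k$, Lemma~\ref{lem:section} gives $f_j$ with $\sup_M|f_j|=1$ and
\begin{equation}\label{eq:destab}
\Lambda_{f_j}(u_j)\le-\tfrac12J(u_j)\qquad\text{for large }j .
\end{equation}
Their weights lie in a finite set $\mathcal W$ that does not depend on $t_0$. Shrink $B$ to an affine neighbourhood of $t_1$ over which $\cR_\lambda$ is free for each $\lambda\in\mathcal W$. Write $F_\lambda$ for the corresponding function $F$.

\emph{Choice of $\delta$ and $\beta$.} On $Y_{t_1}$ we have $\tilde\cK\ge\sigma J-C$. For $f\ne0$, \eqref{eq:Gibbs} and Lemmas~\ref{lem:uniform}(i) and~\ref{lem:energy}(i) give
\[
\Lambda_f(w)\ge-\alpha^{-1}\Ent(\mu_w)-C_f\ge-\alpha^{-1}\big(\tilde\cK(w)+AJ(w)\big)-C_f .
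\]
So we can fix $\delta\in(0,\alpha/4]$ such that $\tilde\cK+\delta\Lambda_f\ge\frac\sigma2J-C_f$ for all $f\neq0$. Put $\epsilon=\min(\sigma/2,\delta/8)$, and fix $\beta$ large enough for Proposition~\ref{prop:compare}. By \eqref{eq:lower},
\begin{equation}\label{eq:finite}
F_\lambda(t_1,f)>-\infty\qquad\text{for all }\lambda\in\mathcal W\text{ and }f\ne0 .
\end{equation}

\emph{The non-coercive fibres.} If $Y_{t_0}$ is not coercive, then \eqref{eq:upper} and \eqref{eq:destab} give $\cD_{t_0,f_j}(u_j)\le-\frac\delta4J(u_j)$ for large $j$. Along a subsequence the $f_j$ have a common weight $\lambda\in\mathcal W$. By Proposition~\ref{prop:Lelong} there is $c'>0$, independent of $t_0$, such that $t_0$ lies in the projection to $B$ of one of the sets
\[
Z_\lambda=\{(t,f):f\ne0,\ \nu(F_\lambda,(t,f))\ge c'\},\qquad\lambda\in\mathcal W .
\]
Scaling $f$ changes $F_\lambda$ by a constant. So by Proposition~\ref{prop:algebraic}, $Z_\lambda$ defines a closed algebraic subset of $B\times\mathbb P^{l-1}$, and its projection is Zariski closed. By \eqref{eq:finite} this projection does not contain $t_1$. The complement of these finitely many projections is the required neighbourhood.
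\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that all three sets in the statement are constructible.

Suppose the family is algebraic. By Noetherian induction, it suffices to take $B$ irreducible and prove constructibility over some dense open subset. By Chevalley's theorem we may also make a dominant generically finite base change. Normalize the closure of $\cY$. By generic flatness and generic normality, after shrinking $B$ and embedding again we have a normal family.

The graded automorphisms of the generic fibre form a linear algebraic group over $\C(B)$. Choose a maximal torus of this group containing $T^\C$. It splits over a finite extension of $\C(B)$. After the corresponding base change and further shrinking, we obtain a normal family that is equivariant for a torus $T'\supseteq T$, with $T'$ maximal at every point.

Theorems~\ref{thm:CC} and~\ref{thm:open}, applied to $T'$, show that the extremal locus of this family is Zariski open. The constant scalar curvature locus equals it or is empty, according to whether $\ell=0$; by Lemma~\ref{lem:uniform}(iv) this does not depend on $t$. The locus in (ii) equals it or is empty, according to whether $T'=T$. This proves constructibility for algebraic families.

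For a holomorphic family, the coefficients of the defining polynomials give, locally on $B$, a holomorphic map to a finite dimensional space $\mathbb A$ of tuples of polynomials of fixed weights. The tuples that define a cone as a smooth scheme form a constructible subset of $\mathbb A$. By generic flatness, this subset is a finite union of bases of algebraic families. So each of our three sets is locally the preimage of a constructible subset of $\mathbb A$. This proves (i).

A constructible set that is open in the Euclidean topology is Zariski open. So it remains to see that the set in (ii) is open. After pulling back to a resolution we may assume that $B$ is smooth. Let $t_0$ belong to the set. The nearby fibres are extremal by \cite[Corollary 2]{vC}.

By the structure theorem for the automorphisms of a Sasaki-extremal manifold~\cite{BGS}, the only $T$-invariant holomorphy potentials at $t_0$ are those of $\ft\otimes\C$. These potentials form the kernel of an elliptic operator on invariant functions, whose dimension is upper semicontinuous in $t$. Hence $T$ remains maximal near $t_0$.
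\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Clearly (b) implies (a). Assume (a). The extremal Reeb fields of a fixed cone form an open set~\cite{BGS}, so in (a) we may take $\xi$ rational. There are only countably many rational $\xi$. So for one of them, the extremal locus is not contained in a proper closed analytic subset of $B$.

By Theorem~\ref{thm:main}(i), near each point either this locus or its complement has nowhere dense analytic closure. Since $B$ is connected, the same alternative holds at every point. It must be the second, which is (b).

Under the final hypothesis, \cite[Theorem 1]{vC} gives an extremal Reeb field in $\ft^+$ for every $t$ in a nonempty open set. So (a) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Kahler}]
Locally on $B$, embed the family by a high power of $L_t$, and take the punctured affine cones with $T=S^1$. Sasaki metrics with this Reeb field correspond to K\"ahler metrics in a fixed multiple of $c_1(L_t)$. The first assertion is now Theorem~\ref{thm:main}(i).

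The circle is maximal exactly when $\Aut(X_t,L_t)$, taken modulo scalars, contains no nontrivial torus. In that case an extremal metric is cscK, so the group is reductive, and hence finite. The converse is clear. So the last assertion is Theorem~\ref{thm:main}(ii).
\end{proof}

\section{Examples}

\begin{xpl}\label{ex:MU}
The Mukai--Umemura threefold is K\"ahler--Einstein. It has arbitrarily small deformations with no holomorphic vector fields and no K\"ahler--Einstein metric~\cite{Tia}, and these have no extremal metric in the anticanonical class. So for the family of anticanonical cones with $T=S^1$, the extremal locus is not open. Thus ``constructible'' cannot be replaced by ``open'' in Theorem~\ref{thm:main}(i), and maximality is needed in (ii).
\end{xpl}

\begin{xpl}
Let $(X,L)$ be a polarized manifold of dimension at least two with no holomorphic vector fields. Fix positive rational numbers $\epsilon_1,\dots,\epsilon_k$. Consider the configurations of $k$ distinct points for which the class $L-\sum\epsilon_iE_i$ on the blow-up is ample and contains a cscK metric. By Corollary~\ref{cor:Kahler}, they form a Zariski open set. So if there is one such configuration, all the exceptions lie on finitely many proper subvarieties. The $\epsilon_i$ need not be small.
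\end{xpl}

\begin{xpl}
Let $Y$ be the cone over a toric 3-Sasaki 7-manifold with $b_2\ge2$, with one of its Reeb fields $\xi_1$ and the maximal torus $T^3$. In \cite[\S5]{vC}, Sasaki-extremal metrics are constructed on the small $T^3$-equivariant deformations of $Y$, for Reeb fields $\xi$ near $\xi_1$. Fix such a $\xi$, and take any $T^3$-equivariant holomorphic family containing $Y$ over a connected complex manifold. By Theorem~\ref{thm:main}(ii), every member outside a proper analytic subset of the base is extremal for $\xi$, however far it lies from $Y$.
\end{xpl}

\end{document}
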